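# The Saff–Varga width conjecture is false: the sharp exponent is 2/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saff and Varga conjectured that if no section of the Taylor series of an entire function vanishes in a region $|y|\le Kx^{1-\beta}$, $x\ge x_0$, then the function has order at most $2\beta$. We prove that the largest possible order is exactly $5\beta/2$. We also prove the conjectured bound, in every direction, when the maximum modulus grows sufficiently regularly.

## 1. Introduction

Let $f(z)=\sum a_kz^k$ be entire, with sections $p_n(z)=\sum_{k\le n}a_kz^k$ and maximum modulus $M(r)$. For $\beta,K,x_0>0$ put
$$S(\beta,K,x_0)=\{x+iy:\ x\ge x_0,\ |y|\le Kx^{1-\beta}\}.$$
The *width conjecture* of Saff and Varga ([SV2], [ESV, p. 5]; see also [HL, Ch. 2]) says that if $f$ has finite order $\lambda>2\beta$, then no rotation of this region is free of the zeros of all the $p_n$. A stronger *modified width conjecture* appears in [ESV, p. 6].

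**Previous results.** For general functions of positive finite order, Carlson [C] and Rosenbloom [R] showed that the sections cannot omit a sector. This corresponds to $\beta=0$. I know of no earlier theorem valid for all such functions with $\beta>0$.

For $e^z$ the exponent $\beta=1/2$ is exact [NR, SV1]. Edrei, Saff and Varga [ESV] treated Mittag-Leffler functions and $\mathcal L$-functions, and Norfolk [N] treated ${}_1F_1(1;b;z)$.

Vargas [V1, V2] considered functions that behave like $z^a\exp(z^\lambda)$ around finitely many rays and are exponentially smaller elsewhere. He obtained scaling limits for their sections and deduced the modified conjecture inside the sectors of maximal growth. On the central rays he needs a restriction on the exponents $a$.

**New results.** Call the ray $\arg z=\theta$ *$\beta$-sparse* if there are constants $Z,k_0,r_0$ and $c>0$ such that every $p_k$ with $k\ge k_0$ has at most $Z$ zeros in each disc
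$$|z-re^{i\theta}|\le cr^{1-\beta},\qquad r\ge r_0 .$$
This holds in particular if the sections omit $e^{i\theta}S(\beta,K,x_0)$.

**Theorem A.** *Let $f$ be any entire function and let $\beta>0$. If some ray is $\beta$-sparse, then*
$$\log M(r)=O\big(r^{5\beta/2}(\log r)^{12}\big).$$

So if $f$ has order $\lambda>0$ and $0<\beta<2\lambda/5$, then along every ray there are discs of radius $r^{1-\beta}$ containing arbitrarily many zeros of a section.

**Theorem B.** *For all $\beta,K,x_0>0$ there is an entire function of order exactly $5\beta/2$ none of whose sections vanishes in $S(\beta,K,x_0)$. If $\beta<1$, one may also take $x_0=0$.*

For example, there is a function of order one whose sections all omit $|y|\le x^{3/5}$, $x\ge0$. Thus the width conjecture fails for every order $\lambda\in(0,\infty)$.

The modified conjecture, as stated in [V2, §1.3], fails too. It requires zeros in discs centred at points $\rho e^{i\theta}\to\infty$ with radius $O(\rho^{1-\lambda/2+\varepsilon})$. For $\theta=0$ and small $\varepsilon$, these discs lie in the zero-free region.

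The conjectured exponent is correct under either of two simple hypotheses.

**Theorem C.** *Suppose the ray $\arg z=\theta$ is $\beta$-sparse, and that either*

*(a) $\log M(r)=\sigma r^\lambda+O(r^\varepsilon)$ for some $\sigma,\lambda>0$ and every $\varepsilon>0$, or*

*(b) all $a_k\ge0$ and $\theta=0$.*

*Then $f$ has order at most $2\beta$.*

The growth hypotheses of [V1, V2] give $\log M(r)=r^\lambda+O(\log r)$. So (a) proves the original conjecture for that whole class, in all directions and with no restriction on the exponents. It does not give the finer scaling limits.

**Tools and conventions.** We use Sturm's comparison theorem and the following classical facts.

- *Markov:* $\|P'\|_I\le 2(\deg P)^2|I|^{-1}\|P\|_I$ for sup norms on an interval $I$.
- *Schottky:* if $u$ is holomorphic in a disc and omits $0$ and $1$, then $1+\log^+|u|$ varies by at most an absolute factor on the concentric disc of half the radius.
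- *Descartes:* multiplying a nonzero real polynomial in $u$ by $1-u$ adds at least one sign change to its coefficients.

The letters $C,c$ denote positive constants. Other notation is local to each section.

## 2. Polynomials that are small on $[0,1]$

Borwein, Erdélyi and Kós [BEK] showed that a nonzero polynomial of degree $H$ with coefficients in $\{-1,0,1\}$ has sup norm at least $e^{-C\sqrt H}$ on $[0,1]$. We need an estimate of this kind that is additive over groups of coefficients. The proof combines test polynomials, as in [BEK], with Stieltjes' electrostatic description of extremal points.

**Lemma 1.** *Fix $A>0$. Let $n$ be large, $\mathcal L=\log n$, and $D,H,K\ge1$. Let $P(z)=\sum_{k=0}^nc_kz^k$ satisfy $\max|c_k|=1$ and $|P|\le e^{-2D}$ on $[0,1]$. Put*
$$r_k(q)=\sum_{l\ge k}c_lq^{l-k},\qquad w_k=\max\Big(n^3e^{-D},\ \max_{0\le q\le1}|r_k(q)|\Big).$$
*Call $k$ exposed if $|c_k|\ge n^{-3}w_k$. Suppose the exposed indices are partitioned into at most $K$ classes so that*
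$$l-k\le H\quad\text{and}\quad |c_k|\le n^A|c_l|$$
*whenever $k<l$ lie in one class. Then $D\le C_AK\sqrt H\,\mathcal L^6$.*

**Proof.** We may assume $D\ge\mathcal L^2$, so $e^{-D/2}$ is smaller than any fixed power of $1/n$.

Choose $\nu$ with $|c_\nu|=1$. Then $\nu\ge1$, and $\nu$ is exposed. Since
$$|r_{\nu-1}(1/3)-r_{\nu-1}(0)|=\tfrac13|r_\nu(1/3)|\ge\tfrac16,$$
we have $w_{\nu-1},w_\nu\ge1/12$.

*Step 1: test polynomials.* Let $N=\lfloor D/(C_0\mathcal L)\rfloor$, with $C_0$ a large absolute constant. A *test polynomial* is a polynomial $\pi$ of degree at most $2N$, nonnegative on $\mathbb R$, with $\pi\le12$ on $J_0=[\nu-\frac34,\nu-\frac14]$. Expansion in the Chebyshev polynomials of $J_0$ shows that its coefficients, and its values on $[0,n]$, have modulus at most $n^{CN}$.

We have
$$\sum_kr_k(q)z^k=\frac{zP(z)-qP(q)}{z-q}.$$
Repeated use of Markov's inequality gives $|\sum_k k^jr_k(q)|\le3n^2(2n^2)^je^{-2D}$. Hence every test polynomial satisfies
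$$\Big|\sum_{k=0}^n\pi(k)r_k(q)\Big|\le e^{-D}\qquad(0\le q\le1).\tag{1}$$
Also $n^3e^{-D}\pi(k)\le e^{-D/2}$, so
$$\pi(k)w_k>e^{-D/2}\ \Longrightarrow\ w_k=|r_k(q)|\text{ for some }q\in[0,1].\tag{2}$$

*Step 2: a weight.* Put $v_k=(1-n^{-3})^{-k}w_k$, so that $w_k\le v_k\le2w_k$. Since $w_k\le|c_k|+w_{k+1}$, we have $v_{k+1}\ge v_k$ whenever $k<n$ is not exposed.

For exposed $l$, let $e(l)$ be the largest element of its class. Let $W(k)$ be the maximum of $v_k$ and all $v_l$ with $l$ exposed and $l\le k\le e(l)$. On $(k,k+1)$ set $W=\min(W(k),W(k+1))$. Then $W$ is positive and upper semicontinuous on $[0,n]$, and $W\ge1/12$ on $J_0$.

Let $\Sigma$ be the union of $\{0,n\}$ and the convex hulls of the classes. At integers outside $\Sigma$ we have $W(k)\le2w_k$.

Call an integer $k$ *tight* if $W(k)\le2n^{A+3}w_k$. Call it *terminal* if it is $n$ or the largest element of a class.

- If $k=0$ or $W(k)>W(k-1)$, then $W(k)=v_k$, so $k$ is tight.
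- If $k=n$ or $W(k)>W(k+1)$, then $k$ is terminal and tight.

To see the second statement, note that unless $k=n$ and $W(n)=v_n$, we must have $W(k)=v_l$ with $k=e(l)$. Then $v_l\le2n^3|c_l|\le2n^{A+3}|c_k|\le2n^{A+3}w_k$.

*Step 3: extremal points.* Choose $x_1,\dots,x_N\in[0,n]$ to maximize
$$\prod_{i<j}(x_i-x_j)^2\prod_iW(x_i).$$
For an index $i$ and $h>0$, put
$$\pi_{i,h}(x)=\frac1{W(x_i)}\prod_{j:\,|x_j-x_i|>h/10}\Big(\frac{x-x_j}{x_i-x_j}\Big)^2 .$$
Say that $x_i$ is *$h$-crowded* if at least $(A+5)\mathcal L$ other points lie within $h/10$ of it. Replacing $x_i$ by $x\in[0,n]$ cannot increase the maximized product. So for $h$-crowded $x_i$,
$$\pi_{i,h}(x)W(x)\le\begin{cases}1,&|x-x_i|\ge h/5,\\ n^{-A-5},&|x-x_i|\ge h.\end{cases}\tag{3}$$

A tight integer $x_i=k$ cannot be $1$-crowded. Otherwise $\pi=\pi_{i,1}$ is a test polynomial with
$$\pi(k)w_k\ge\tfrac12n^{-A-3},\qquad\sum_{l\ne k}\pi(l)w_l\le n^{-A-4},$$
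which contradicts (1) and (2).

*Step 4: forces.* Put $F_i=\sum_{j\ne i}(x_i-x_j)^{-1}$. By maximality, $F_i\le0$ if $W=W(x_i)$ just to the right of $x_i$, and $F_i\ge0$ if the same holds just to the left. By Step 2, $F_i\ne0$ only at tight integers, and $F_i>0$ only at terminal ones.

With $\omega(x)=\prod(x-x_i)$ we have
$$\frac{\omega''(x)}{\omega(x)}=V(x):=\sum_i\frac{2F_i}{x-x_i}.$$
Suppose $F^*=\max|F_i|$ is positive and is attained at $x_i=k$. For $|x-k|\le\frac12$, the other terms of $V$ total $O(F^*\mathcal L)$, because their poles are distinct integers. Take $b=c/\mathcal L$ with $c$ small. Then $V\le-F^*/b$ on one of the intervals $(k-b,k)$ and $(k,k+b)$.

By Sturm's theorem, $\omega$ has at least $c\sqrt{F^*b}-2$ zeros in that interval. Since $x_i$ is not $1$-crowded, $F^*\le C\mathcal L^3$. Finally $\sum F_i=0$, and at most $K+1$ of the $F_i$ are positive. Therefore
$$\max|F_i|\le C\mathcal L^3,\qquad\sum|F_i|\le CK\mathcal L^3.\tag{4}$$

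*Step 5: points in or near $\Sigma$.* Let $g=\omega'/\omega$. At $z=x+iy$ with $y>0$, we have $g^2=V-g'$ and $|g'|\le|\operatorname{Im}g|/y$. Hence $|g|\le1/y+\sqrt{|V|}$, and
$$\#\{j:|x_j-x|\le y\}\le2y|g(z)|\le2+2y\sqrt{|V(z)|}.\tag{5}$$
Taking $y=1$ shows that every unit interval contains $O(\mathcal L^2)$ points.

The class hulls are covered by at most $K$ distinct intervals $[(a-1)H,(a+1)H]$, with integers $0\le a\le n+1$. By (4), the sum of $|V(aH+iH)|$ over these $a$ is at most $CK\mathcal L^4/H$. By (5) and Cauchy–Schwarz, the hulls contain $O(K\sqrt H\mathcal L^2)$ points. A further $O(K\mathcal L^5)$ points lie within $\mathcal L^3$ of $\Sigma$.

*Step 6: the remaining points.* Suppose $h=\operatorname{dist}(x_i,\Sigma)\ge\mathcal L^3$. We claim that $x_i$ is not $h$-crowded.

Granting this, a dyadic decomposition in $h$ shows that each of the at most $K+1$ components of $[0,n]\setminus\Sigma$ contains $O(\mathcal L^2)$ such points. Then $N\le CK\sqrt H\mathcal L^5$, which proves the lemma.

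Suppose then that $x_i$ is $h$-crowded. Since $\nu\in\Sigma$, (3) shows that $\pi=\pi_{i,h}$ is a test polynomial. Within distance $1$ of $x_i$, Step 5 gives $|(\log\pi)''|\le C\mathcal L^2/h\le1$. Hence $\pi W\ge e^{-1/8}$ at $\lfloor x_i\rfloor$ or at $\lceil x_i\rceil$, and so
$$B:=\max_l\pi(l)w_l\ge\tfrac14 .$$
By (3), this maximum is attained at some $k$ in $\mathcal J=\{l:|l-x_i|<h\}$. No index in $\mathcal J$ is exposed. So (2) gives $w_k=|r_k(q)|$ for some $q\in(0,1]$. We show that
$$|r_l(q)-q^{k-l}r_k(q)|\le3n^{-2}w_l\qquad(l\in\mathcal J).\tag{6}$$

Let $Y=w_jq^j$ be the maximum of $w_mq^m$ over $m$ between $l$ and $k$ inclusive. Since $q^mr_m(q)=\sum_{s\ge m}c_sq^s$,
$$|q^lr_l(q)-q^kr_k(q)|\le n^{-2}Y.\tag{7}$$
If $w_j=n^3e^{-D}$, then $Y$ is attained at $\min(k,l)$. Otherwise $w_j=|r_j(\tilde q)|$ for some $\tilde q\in(0,1]$. Let $j'=\max(k,l)$ if $\tilde q\le q$, and $j'=\min(k,l)$ if $\tilde q>q$. For $m$ between $j$ and $j'$ we have $\tilde q^{\,m-j}\le q^{m-j}$. Summing over these $m$,
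$$w_j\le \tilde q^{\,j'-j}|r_{j'}(\tilde q)|+\sum_m|c_m|\tilde q^{\,m-j}\le q^{j'-j}w_{j'}+n^{-2}w_j .$$
In both cases $Y\le2\max(w_lq^l,w_kq^k)$. By (7), $w_kq^k\le w_lq^l+n^{-2}Y$. Thus $Y\le3w_lq^l$, and (7) gives (6).

Since $\pi\ge0$, (6) yields
$$\Big|\sum_{l\in\mathcal J}\pi(l)r_l(q)\Big|\ge B(1-3/n).$$
By (3), the other terms total at most $n^{-4}$. This contradicts (1). ∎

## 3. Proofs of Theorems A and C

We may assume that $f$ is transcendental and $\theta=0$. Constants may depend on $f$ and on the sparseness data. Put
$$\ell_k(t)=\log|a_k|+kt,\qquad\mu(t)=\max_k\ell_k(t).$$
Fix $t_*>\max(0,\log r_0)$ with $f(e^{t_*})\ne0$. For large $T$, let $n$ be the right derivative of $\mu$ at $T$, that is, the central index. Put
$$\mathcal L=\log n,\qquad\delta=c_0e^{-\beta T},\qquad F(t)=p_n(e^t),$$
with $c_0$ small. Our aim is to bound $n$, so we assume $n\ge\delta^{-2}$. Then $T=O(\mathcal L)$.

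For $k>k_0$ with $a_k\ne0$, let
$$u_k(s)=\frac{p_k(e^s)}{a_ke^{ks}}.$$
This function equals $0$ where $p_k(e^s)=0$, and equals $1$ where $p_{k-1}(e^s)=0$. So it takes these values at no more than $2Z$ points of each disc $|s-t|\le\delta$ with $t\in[t_*,T+1]$.

Let $c_1=1/(100(Z+1))$. For $0<\rho\le\delta$, cut $[t_*,\infty)$ into consecutive closed intervals of length $c_1\rho$, called *$\rho$-cells*.

**Lemma 2.** *Let $\mathcal L^2\le k\le n$ and $a_k\ne0$. Suppose $|u_k|<n^7$ on $[t,t+\rho]\subset[t_*,T+1]$. Then $n^7\le|u_k|\le n^{C_1}$ on some $\rho$-cell contained in $[t_*,t]$. Here $C_1$ depends only on $Z$.*

**Proof.** Call a cell *clean* if $u_k\ne0,1$ within distance $2c_1\rho$ of its midpoint. Each exceptional point spoils at most five cells. So among any $10Z+1$ consecutive cells in $[t_*,T+1]$, one is clean.

Points in two successive clean cells can be joined by a path of length $O(\rho)$ that stays at distance at least $c\rho$ from the exceptional points: use a suitable horizontal line with $|\operatorname{Im}s|\le c_1\rho$. By Schottky's theorem along this path, the values of $1+\log^+|u_k|$ on the two cells are comparable, with a constant depending only on $Z$.

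On $[t_*,t_*+\delta]$ we have $|p_k(e^s)|\ge c$ and $|a_k|e^{ks}\le Ce^{-k}$, so $|u_k|\ge n^7$ there. Both this interval and $[t,t+\rho]$ contain clean cells. Take the first clean cell containing a point where $|u_k|<n^7$. The preceding clean cell has the required properties. ∎

Put $A=C_1+1$. If $|F(s)-p_k(e^s)|\le2n^6e^{\ell_k(s)}$ on the cell supplied by Lemma 2, then on that cell
$$0\le\log|F|-\ell_k\le A\mathcal L.\tag{8}$$

From now on let $\eta=c_1\delta$ and $\rho=\eta/(10\mathcal L)$. There are $O(\mathcal L^2/\delta)$ $\rho$-cells $I\subset[t_*,T]$. For each one, let $\mathcal C(I)$ be the set of $k\le n$ satisfying (8) throughout $I$.

If $k<l$ belong to $\mathcal C(I)$, then $|\ell_k-\ell_l|\le A\mathcal L$ on $I$. Consequently, for a suitable constant $C_2$,
$$l-k\le H:=C_2\mathcal L^2/\delta,\qquad\ell_k\le\ell_l+A\mathcal L\ \text{ on }[\min I,\infty).\tag{9}$$

Fix $y\in[n/2,n]$. The convex function $\mu$ has a corner $t_1\in(t_*,T]$ where its slope jumps from $m^-<y$ to $m\in[y,n]$. For $t\ge t_1$ we have $|u_m(t)|\le n+1$. For $t\le t_1$ and $k\ge m$ we have $\ell_k(t)\le\ell_m(t)$, so $|F(t)-p_m(e^t)|\le ne^{\ell_m(t)}$. Lemma 2, applied with $\delta$-cells, therefore gives an interval $[a,a+\eta]\subset[t_*,t_1]$ such that
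$$0\le\log|F|-\ell_m\le A\mathcal L\quad\text{on }[a,a+\eta].\tag{10}$$
In particular, $m$ belongs to some $\mathcal C(I)$.

**Lemma 3.** *There is an interval $J\supset[m^-,m]$ with $|J|\ge H$ that meets $\mathcal C(I)$ for at least $c|J|\delta H^{-1/2}\mathcal L^{-9}$ cells $I$.*

**Proof.** If $m-m^-\le H$, take $J=[m-H,m]$. Otherwise put $\Lambda=\mu-\ell_m$. On $[a,a+\eta/2]$,
$$c\mathcal L^2\le(m-m^-)\eta/2\le\Lambda\le nT .$$
So $\Lambda$ cannot double at each of $\lfloor5\mathcal L\rfloor$ consecutive steps of length $\rho$. Hence there is an interval $[t_0-\rho,t_0]\subset[a,a+\eta/2]$ with $\Lambda(t_0-\rho)\le2\Lambda(t_0)$. Put
$$D=\Lambda(t_0)/3,\qquad J=[m-6D/\rho,\ m],\qquad P(z)=z^{n^2-n}e^{-\mu(t_0)}p_n(e^{t_0}z).$$
Then $|J|\ge m-m^->H$, and the largest coefficient of $P$ has modulus $1$.

On $[e^{-\rho},1]$, (10) gives $|P|\le n^Ae^{-3D}\le e^{-2D}$. On $[0,e^{-\rho}]$,
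$$|P|\le(n+1)e^{-(n^2-n)\rho}\le e^{-2D},$$
because $\rho\ge cn^{-1/2}/\mathcal L$ and $D=O(n\mathcal L)$.

We apply Lemma 1 with $n^2$ in place of $n$. If the index $k+n^2-n$ is exposed, then
$$\ell_k(t_0)\ge\mu(t_0)-D=\ell_m(t_0)+2D,\qquad\Big|\sum_{l=k}^na_le^{lt}\Big|\le n^6e^{\ell_k(t)}\quad(t\le t_0).\tag{11}$$
The first inequality forces $k<m$. It also gives $(m-k)\rho\le\Lambda(t_0-\rho)\le6D$, so $k\in J$.

On $[t_0-\rho,t_0]$ we have $\ell_k\ge\ell_m+2D$. Hence $|F|\le e^{\ell_k}$ there by (10), and $|u_k|\le n^6+2$ by (11). If $k\ge\mathcal L^2$, Lemma 2 and (11) show that $k\in\mathcal C(I)$ for some $I\subset[t_*,t_0]$.

Group the exposed indices by choosing one such cell for each, and put those with $k<\mathcal L^2$ in classes of their own. By (9), these classes satisfy the hypothesis of Lemma 1. If $K_J\ge1$ is the number of cells for which $\mathcal C(I)$ meets $J$, we obtain
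$$|J|\rho/6=D\le C(K_J+\mathcal L^2)\sqrt H\mathcal L^6\le CK_J\sqrt H\mathcal L^8 .\qquad∎$$

**Proof of Theorem A.** Finitely many intervals from Lemma 3 cover $[n/2,n]$. By the Vitali covering lemma, some disjoint subfamily has total length at least $n/6$. By (9), each $\mathcal C(I)$ meets at most three members of this subfamily. Thus
$$n\delta H^{-1/2}\mathcal L^{-9}\le C\mathcal L^2/\delta,$$
that is, $n\le C\delta^{-5/2}\mathcal L^{12}$.

It follows that $\mathcal L=O(T)$ and $n=O(e^{5\beta T/2}T^{12})$. The last bound also holds when $n<\delta^{-2}$. Integration gives $\mu(T)=O(e^{5\beta T/2}T^{12})$, and $M(r)\le2e^{\mu(\log2r)}$ finishes the proof. ∎

**Proof of Theorem C.** Let $G$ be the largest of the jumps $m-m^-$ above. Every $y\in[n/2,n]$ is within $G$ of some $\mathcal C(I)$, so
$$n\le C\mathcal L^2\delta^{-1}(H+G).\tag{12}$$

In case (b), $F\ge e^\mu$ on $[t_*,T]$. Then (10) gives $(m-m^-)\eta\le\mu(a)-\ell_m(a)\le A\mathcal L$. So $n=O(e^{2\beta T}T^4)$, and the order is at most $2\beta$.

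In case (a), the standard estimate $\log M(e^t)=\mu(t)+O(t)$ for functions of finite order gives $\mu(t)=\sigma e^{\lambda t}+O(e^{\varepsilon t})$. With $h=e^{-\lambda T/2}$, convexity gives
$$(m-m^-)h\le\mu(t_1+h)+\mu(t_1-h)-2\mu(t_1)=O(e^{\varepsilon T}).$$
By (12), $n\le CT^4\big(e^{2\beta T}+e^{(\beta+\lambda/2+\varepsilon)T}\big)$ for all large $T$. Hence $\lambda\le\max(2\beta,\beta+\lambda/2)$, which means $\lambda\le2\beta$. ∎

## 4. Proof of Theorem B

The function will be a sum of polynomial blocks. The $j$th block starts at degree about $j^{5/2}$ and has $j^{1-o(1)}$ terms. Near the positive axis, at most two blocks matter at a time. We arrange that whenever a block is comparable in modulus to an initial segment of the next block, their ratio is almost imaginary. They then cannot cancel.

### 4.1 Controlling the sections of a block

**Lemma 4.** *Let $H\to\infty$ through odd integers. Let $\Delta$ be even with $H^{1/4}\le\Delta=o(\sqrt H)$, and let $0<\rho=o(1/H)$. Put $\mathcal U=\{u:|u|\ge1-\rho,\ |\arg u|\le\rho\}$. For large $H$ there is a real polynomial $\Phi$ of degree $H+1-\Delta$, depending only on $H$ and $\Delta$, with the following properties.*

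*(i) We have $\frac14\le\Phi(1)\le(3H/\Delta)^\Delta$ and $|\Phi|\ge\frac16$ on $\mathcal U$. For $|u-1|\le\rho$, $\Phi(u)=(1+o(1))\Phi(1)$.*

*(ii) Let $Q$ be monic of degree $\Delta$ with all its zeros in $|u-1|\le\rho$, and let $S_0,\dots,S_{H+1}$ be the sections of $Q\Phi$. The coefficients of $Q\Phi$ are $O(1)$. Uniformly in $Q$ and in $k\le H$,*
$$S_k(u)=(-1)^k+o(1)\quad(|u-1|\le\rho),\qquad|S_k(u)|\ge\tfrac12\quad(u\in\mathcal U).$$

**Proof.** Let $g$ be the orthogonal projection of $(-1)^k$, in $\ell^2\{0,\dots,H\}$, onto the real polynomials of degree at most $\Delta-2$. By symmetry $g(H-x)=-g(x)$, so $\deg g\le\Delta-3$. Write $\|\cdot\|$ for the sup norm on $[0,H]$.

Let $h$ be the polynomial with $h(x)+h(x+1)=g(x)$. Markov's inequality and Taylor's formula give $\|h(\cdot+1)-h\|\le\|h\|/2$. Hence $\|h\|$ and $\|h(\cdot+1)\|$ are at most $\|g\|$, and
$$\sum g(k)^2=\sum(-1)^kg(k)=h(0)-h(H+1)\le2\|g\|.$$
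By Markov's inequality again, $|g|\ge\|g\|/2$ at $cH/\Delta^2$ or more integers. Therefore $\|g\|=O(\Delta^2/H)=o(1)$ and $\sum g(k)^2=o(1)$.

By orthogonality we may define a polynomial $\Phi$ by
$$\mathcal M(u):=\sum_{k=0}^H\big((-1)^k-g(k)\big)u^k=(1-u)^{\Delta-1}\Phi(u).$$
The coefficients of $(1+u)\mathcal M$ are
$$1-g(0),\qquad-g(k)-g(k-1)\quad(1\le k\le H),\qquad-1-g(H).$$
They have $\ell^2$ norm $O(1)$ and at most $\Delta-1$ sign changes. By Descartes' lemma, $(1+u)\Phi$ has nonnegative coefficients. Its first and last coefficients are $1+o(1)$.

Since $H\rho\to0$, this gives all of (i) except the upper bound for $\Phi(1)$. That bound follows from
$$\Phi(1)=\frac{|\mathcal M^{(\Delta-1)}(1)|}{(\Delta-1)!}\le2\binom{H+1}{\Delta}\le(3H/\Delta)^\Delta .$$

For (ii), write $Q\Phi=(1-u)\mathcal M+E$, where $E=(Q-(u-1)^\Delta)\Phi$. By Cauchy's formula, every partial sum of the coefficients of $E$ is bounded by
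$$\int_{|u|=1}|E(u)|\min\Big(H+2,\frac2{|u-1|}\Big)|du|.$$
On the arc $|u-1|\le\Delta/(10H)$ we have $|\Phi|\le2\Phi(1)$, so
$$|E|\le4\big(\Delta/(9H)\big)^\Delta\Phi(1)\le4\cdot3^{-\Delta}.$$
This arc contributes $o(1)$.

Off this arc, $|Q/(u-1)^\Delta-1|\le2\Delta\rho/|u-1|$, so the integrand is at most $4\Delta\rho|\mathcal M|/|u-1|$. On the left half of the circle, $\mathcal M$ has $L^2$ norm $O(\sqrt H)$ and $|u-1|\ge1$. On the rest of the right half, $|\mathcal M|\le|(1+u)\mathcal M|$ has $L^2$ norm $O(1)$, and $1/|u-1|$ has $L^2$ norm $O(\sqrt H)$. By Cauchy–Schwarz these parts contribute $O(\Delta\rho\sqrt H)=o(1)$.

Thus $S_k(1)=(-1)^k+o(1)$ for $k\le H$, and the coefficients of $Q\Phi$ are bounded. Summation by parts gives
$$S_k(u)=S_k(1)u^k+(1-u)\sum_{l<k}S_l(1)u^l .$$
This proves the assertion for $|u-1|\le\rho$.

On $\mathcal U$ we have $|1-u|\le|u|-1+3\rho$ and $|u|^k\ge1-o(1)$. Hence $|1-u|\sum_{l<k}|u|^l=O(|u|^k)$, and
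$$S_k(u)=\frac{2u(-u)^k+1-u}{1+u}+o(|u|^k).$$
The same two inequalities show that the right side has modulus at least $(1-o(1))|u|^k\ge\frac12$. ∎

### 4.2 A polynomial with two flat points

**Lemma 5.** *For every even $d\ge2$ there is a constant $C_d$ with the following property. Let $L\ge C_d$, $0<\xi\le\zeta\le\xi+\sqrt L$ and $\xi\zeta=L^2$. Put*
$$R(x)=\Big(1-\frac{x^d}{\xi^d}\Big)^d\Big(1-\frac{x^d}{\zeta^d}\Big)^d,\qquad q(x)=\sum_{l\ge0}R^{(l)}(x)=\int_0^\infty e^{-y}R(x+y)\,dy .$$
*Thus $q$ has degree $2d^2$ and leading coefficient $L^{-2d^2}$. Let $\Pi=\{x:|x|\le3L,\ |\operatorname{Im}x|\le L^{-2}\}$.*

*(i) All zeros of $q$ lie in $|x|\le2L$. On $\Pi$ there is a branch of $\log q$, real on the real axis, with $|\log q|\le C_d\log L$ and $|(\log q)'|\le C_d$.*

*(ii) For $x\in\Pi$ with $|x|\le\sqrt L$, we have $|\log q|+|(\log q)'|\le C_d(1+|x|)^dL^{-d}$.*

*(iii) Put $\psi(x)=\log q(x)-x$. Suppose $\zeta-\xi\ge1$, $x_*\in\{\xi,\zeta\}$, $0<N\le L^d$ and $x\in\Pi$. Then $w=N(\psi(x)-\psi(x_*))$ satisfies*
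$$|\operatorname{Im}w|\le C_dL^{-1}(1+|\operatorname{Re}w|).$$

**Proof.** Constants here depend on $d$. As $L\to\infty$, $q(Lx)$ tends coefficientwise to $(1-x^d)^{2d}$. This locates the zeros and gives $|q|\le C$ for $|x|\le3L$.

The functional $g\mapsto\int_0^\infty e^{-y}|g(y)|\,dy$ is a norm on the polynomials of degree at most $2d^2$, and differentiation is bounded in this norm. Since $R\ge0$ on $\mathbb R$, we get $|q^{(l)}(t)|\le Cq(t)$ for all real $t$ and all $l$. Taking $l=2d^2$ gives $q(t)\ge cL^{-2d^2}$. Taylor's formula gives
$$|q(x)/q(t)-1|\le\tfrac12,\qquad|q'(x)|\le Cq(t)\qquad(|x-t|\le c).$$
This proves (i).

Since $R$ is a polynomial in $(x/L)^d$ with bounded coefficients and constant term $1$, we have $|q-1|+|q'|\le C(1+|x|)^dL^{-d}$ for $|x|\le\sqrt L$. This proves (ii).

For (iii), note that $\psi'=-R/q$, so $\psi$ decreases on the real axis. Write
$$R(x_*+y)=\gamma y^d\prod_l(1-y/y_l),$$
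where $\gamma>0$ and all $|y_l|\ge1$. Equivalence of norms gives $q(x_*)\asymp\gamma$. Hence in a disc $|x-x_*|\le c$,
$$\psi(x)-\psi(x_*)=-(x-x_*)^{d+1}\chi(x),$$
where $\chi$ is holomorphic, bounded and real on the real axis, and $\chi(x_*)\asymp1$. After shrinking $c$, we have $|\chi|\asymp1$ and $\arg\chi=O(|\operatorname{Im}x|)$. There are three cases.

- If $|x-x_*|\le1/L$, then $|w|\le C/L$.
- If $1/L\le|x-x_*|\le c$, then $\arg w$ is within $C/L$ of a multiple of $\pi$.
- If $|x-x_*|\ge c$, monotonicity gives $|\psi(\operatorname{Re}x)-\psi(x_*)|\ge c'>0$, while $\psi(x)-\psi(\operatorname{Re}x)=O(L^{-2})$.

Each case gives (iii). ∎

### 4.3 The function

Choose a nondecreasing sequence of positive even integers $d_j\to\infty$ so slowly that $d_j\le\log\log j$ and $C_{d_j}\le\log j$ for large $j$. Put
$$L_j=\exp\sum_{l\le j}\frac1{l\,d_l}.$$
Then $j^{1/d_j}\le L_j=j^{o(1)}$ and $L_{j+1}\sim L_j$. Also $(\log j)^{Cd_j}=o(L_j)$ for every fixed $C$. For large $j$ define
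$$N_j=\Big\lfloor\frac{\sqrt j}{L_j}\Big\rfloor,\qquad\Delta_j=2d_j^2N_j,\qquad H_j=2\Big\lfloor\frac j{L_j}\Big\rfloor+1,$$
$$G_j=\Big\lfloor\frac{\beta jN_jL_j}{1+5/d_j}\Big\rfloor,\qquad\tau_j=\frac{N_j}{G_j},\qquad\rho_j=3\tau_jL_j .$$
Thus $G_j\sim\beta j^{3/2}$, $\tau_jL_j\sim1/(\beta j)$ and $N_j\le L_j^{d_j}$.

Lemma 4 applies to $H_j,\Delta_j,\rho_j$ and supplies $\Phi_j$. Put
$$\Gamma_j=-\Delta_j\log(\tau_jL_j)-\log\Phi_j(1).$$
By Lemma 4(i), $\frac13\Delta_j\log j\le\Gamma_j\le2\Delta_j\log j$. So $\Gamma_j=o(\sqrt j)$, and for large $j$,
$$3\log j\le\Gamma_{j+1}/N_j\le\log^2j .$$

Now use Lemma 5 with $d=d_j$ and $L=L_j$. The difference $\psi(\xi)-\psi(\zeta)$ depends continuously on $\zeta-\xi\in[0,\sqrt{L_j}]$. It vanishes when $\zeta=\xi$ and equals $\zeta-\xi+O(\log^2j)$. We can therefore choose $\xi_j,\zeta_j$, with corresponding $q_j,\psi_j,\Pi_j$, so that
$$N_j\big(\psi_j(\xi_j)-\psi_j(\zeta_j)\big)=\Gamma_{j+1}.\tag{13}$$
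Since $|\psi_j'|\le1+\log j$, we have $\zeta_j-\xi_j\ge1$.

Fix a large $j_0$. Start from $k_{j_0}=0$ and $r_{j_0}=A_{j_0}=1$, and set
$$k_{j+1}=k_j+G_j,\qquad r_{j+1}=r_j(1+\tau_j\zeta_j),\qquad A_{j+1}=A_jr_j^{-G_j}e^{N_j\psi_j(\zeta_j)} .$$
With $x_j(z)=(z/r_j-1)/\tau_j$, define
$$B_j(z)=i^jA_jz^{k_j}\,q_j(x_j(z))^{N_j}\,\frac{\Phi_j(z/r_j)}{\Phi_j(1)}=i^jA_jz^{k_j}e^{\Gamma_j}\,(Q_j\Phi_j)(z/r_j).\tag{14}$$
Here $Q_j$ is monic of degree $\Delta_j$, and its zeros lie in $|u-1|\le\rho_j$ by Lemma 5(i). Let
$$f=\sum_{j\ge j_0}B_j .$$
The blocks occupy disjoint ranges of degrees, because $H_j+1<G_j$.

Since $G_j\tau_j^2L_j^2\to0$, we have
$$(1+\tau_jx)^{G_j}=e^{N_jx+o(1)}\qquad(|x|\le3L_j).\tag{15}$$
Together with $N_j\log q_j(\zeta_j)=o(\sqrt j)$, this gives
$$\frac{A_{j+1}z^{k_{j+1}}}{A_jz^{k_j}}=\Big(\frac z{r_j}\Big)^{G_j}e^{N_j\psi_j(\zeta_j)}=\Big(\frac z{r_{j+1}}\Big)^{G_j}e^{o(\sqrt j)}.\tag{16}$$
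Also
$$\log\frac{r_{j+1}}{r_j}=\tau_jL_j\big(1+O(L_j^{-1/2})\big)\ge\frac{1+4/d_j}{\beta j},$$
so
$$\log r_j\sim\beta^{-1}\log j,\qquad r_j^\beta\ge c\,jL_j^4.\tag{17}$$

By (16) and (17), $\log(1/A_j)\sim\beta^{-1}k_j\log j$. Moreover $k_j\sim\frac25\beta j^{5/2}$. All coefficients of $B_j$ have modulus at most $A_je^{o(\sqrt j)}$, and its lowest coefficient has this size. Hence $f$ is entire, of order
$$\limsup_{k\to\infty}\frac{k\log k}{\log(1/|a_k|)}=\frac{5\beta}2 .$$

### 4.4 The zero-free region

Put $r_{j_0-1}=0$. Let $\Omega$ consist of all $z$ with $|z|\ge r_{j_0+1}$ such that
$$|\arg z|\le\frac{\tau_l}{2L_l^2}\quad\text{for every }l\ge j_0\text{ with }r_{l-1}\le|z| .$$
By (17), $r_{l-1}^{-\beta}=o(\tau_lL_l^{-2})$. So $\Omega\supset S(\beta,1,X)$ for some $X$.

We show that the sections of $f$ are uniformly bounded away from zero on $\Omega$. The error terms below are uniform in $z$ and do not depend on $j_0$, so they are as small as required once $j_0$ is large.

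A *piece* of $B_l$ is a nonempty initial segment of it, possibly all of $B_l$. There are positive numbers $\epsilon_l=o(\sqrt l)$ such that every piece $T$ of $B_l$ satisfies
$$|T(z)|\le U_l:=A_l|z|^{k_l}e^{\epsilon_l}\max(1,|z|/r_l)^{H_l+1}\qquad(z\in\mathbb C),$$
$$|T(z)|\ge V_l:=A_l|z|^{k_l}e^{-\epsilon_l}\qquad(z\in\Omega,\ |z|\ge r_{l-1}).$$
Lemma 4(ii) gives the upper bound, and also the lower bound for proper pieces. For $T=B_l$, use Lemma 4(i) and the first formula in (14). Either $x_l(z)\in\Pi_l$, and then $N_l\log q_l=o(\sqrt l)$, or $|x_l(z)|>3L_l$, and then $|q_l|\ge1$ by the location of its zeros.

Fix $z\in\Omega$, and choose $j>j_0$ to minimize $|\log(|z|/r_j)|$. For $l>j_0$ with $l\ne j$ we have $G_{l-1}|\log(|z|/r_l)|\ge\sqrt l/4$. Since $H_l=o(G_l)$, (16) gives
$$V_l\ge100\,U_{l-1}\quad(j_0<l<j),\qquad U_l\le V_{l-1}/100\quad(l>j).\tag{18}$$

**Claim.** *Every piece $T$ of $B_j$ satisfies*
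$$|B_{j-1}(z)+T(z)|\ge\tfrac13\big(|B_{j-1}(z)|+|T(z)|\big).$$

**Proof.** This is clear unless $|B_{j-1}/T|\in[\frac12,2]$. In that case it suffices to show that $B_{j-1}/T$ has argument $\pm\pi/2+o(1)$.

Write $N,L,\psi,\xi,\zeta$ for the quantities with index $j-1$. Put $x=x_{j-1}(z)$ and $x'=x_j(z)$. By the choice of $j$, we have $x\in\Pi_{j-1}$ and $x'\in\Pi_j$. Also $x'=(1+o(1))(x-\zeta)$. Lemma 4(i) and (14)–(16) give
$$B_{j-1}(z)=i^{j-1}A_jz^{k_j}\exp\big(N(\psi(x)-\psi(\zeta))+o(1)\big).$$

Suppose first that $T$ is a proper piece. By Lemma 4(ii), $T=\pm i^jA_jz^{k_j}e^{\Gamma_j+o(1)}$. By (13),
$$B_{j-1}/T=\pm i\,e^{w+o(1)},\qquad w=N(\psi(x)-\psi(\xi)).$$
Here $\operatorname{Re}w=O(1)$, so Lemma 5(iii) gives $\operatorname{Im}w=o(1)$.

Suppose next that $T=B_j$. Then
$$B_{j-1}/T=-i\,e^{w-E+o(1)},\qquad w=N(\psi(x)-\psi(\zeta)),\quad E=N_j\log q_j(x'),$$
and $\operatorname{Re}(w-E)=O(1)$. By Lemma 5(i),
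$$w-E=N\big(\zeta-x+O(\log^2j)\big).$$
Hence $x-\zeta$ and $x'$ are $O(\log^2j)$. Lemma 5(ii) now gives
$$|E|\le(\log j)^{Cd_j}=o(L),\qquad|\operatorname{Im}E|\le(\log j)^{Cd_j}L_j^{-2}=o(1).$$
So $\operatorname{Re}w=o(L)$, and Lemma 5(iii) again gives $\operatorname{Im}w=o(1)$. ∎

Every section $p_n$ of $f$ consists of $B_{j_0}+\dots+B_{m-1}$ followed by a piece of $B_m$, for some $m\ge j_0$.

If $m<j$, then (18) shows that the last piece dominates, and $|p_n(z)|\ge\frac{98}{99}V_m$.

If $m\ge j$, then (18) shows that $p_n(z)$ differs from $B_{j-1}(z)+T(z)$, for a piece $T$ of $B_j$, by at most $(|B_{j-1}(z)|+|T(z)|)/99$. The Claim gives $|p_n(z)|\ge V_{j-1}/4$.

In both cases, by (18),
$$|p_n(z)|\ge V_{j_0}/4=e^{-\epsilon_{j_0}}/4\qquad(z\in\Omega,\ n\ge0).$$

### 4.5 The prescribed constants

The set $f([0,X])\cup\bigcup_np_n([0,X])$ has planar measure zero. Choose $b$ outside it with $|b|<e^{-\epsilon_{j_0}}/4$. Then no $p_n-b$ vanishes in $\Omega$. Since $p_n\to f$ locally uniformly, there is also a complex neighbourhood $\mathcal N$ of $[0,X]$ in which no $p_n-b$ vanishes.

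For small $\varepsilon>0$,
$$\varepsilon\,S(\beta,K,x_0)=S(\beta,K\varepsilon^\beta,\varepsilon x_0)\subset\mathcal N\cup\Omega .$$
This also holds with $x_0=0$ when $\beta<1$. The function $f(\varepsilon z)-b$ has order $5\beta/2$, and none of its sections vanishes in $S(\beta,K,x_0)$. This proves Theorem B. ∎
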